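\documentclass{amsart}

\usepackage{amsmath}
\usepackage{amsfonts}
\usepackage{amssymb}

\numberwithin{equation}{section}

\newtheorem{theorem}[subsection]{Theorem}
\newtheorem{lemma}[subsection]{Lemma}
\newtheorem{corollary}[subsection]{Corollary}

\newcommand{\sym}{\operatorname{sym}^2}
\newcommand{\hf}{\tfrac{1}{2}}
\newcommand{\ep}{\epsilon}
\newcommand{\sumh}{\mathop{{\sum}^{h}}}
\newcommand{\leg}[2]{\Big(\frac{#1}{#2}\Big)}
\newcommand{\Ot}{\widetilde{O}}

\begin{document}

\title[Convolutions of symmetric squares]{Non-vanishing of the convolution of two symmetric square $L$-functions at the central point}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We find the first moment of the degree nine central values $L(\frac12,\sym f\times\sym g)$, with a power saving in the error term. Here $f$ and $g$ run over the Hecke eigenforms of level one with weights in two disjoint ranges of size $K$. It follows that at least $K^{2-\ep}$ of these central values are non-zero. The large sieve just fails to give an asymptotic formula for this moment, and the additional saving comes from Burgess's bound.
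\end{abstract}

\maketitle

\section{Introduction}

A self-dual $L$-function attached to an orthogonal representation has root number $1$, and its central value is not expected to vanish. In high degree this expectation is hard to confirm even for infinitely many members of a family. The self-dual forms make up a very thin part of the spectrum of $GL(n)$, so averages over the whole spectrum say nothing about them. In this paper we consider the question for the Rankin-Selberg convolution of two self-dual cusp forms on $GL(3)$.

Write $H_k$ for the Hecke eigenbasis of the cusp forms of level one and even weight $k$. Let $\lambda_f(n)$ be the eigenvalues of $f\in H_k$, normalized so that $|\lambda_f(n)|\le \tau(n)$. By Gelbart and Jacquet \cite{gj}, $f$ has a cuspidal lift $\sym f$ to $GL(3)$. From the identity $L(s,\sym f)=\zeta(2s)\sum \lambda_f(n^2)n^{-s}$ and the Hecke relations on $GL(3)$, its coefficients are
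\begin{align}\label{coeff}
A_f(m,n)=\sum_{\substack{m=d\alpha^2u\\ n=da^2v}}\mu(d)\lambda_f(u^2)\lambda_f(v^2).
\end{align}
For $f\in H_k$, $g\in H_l$ and $\Re(s)>1$ we have (see \cite[Chapters 6 and 7]{gold})
\begin{align}\label{series}
L(s,\sym f\times \sym g)=\zeta(3s)\sum_{m,n\ge1}\frac{A_f(m,n)A_g(m,n)}{(m^2n)^s}.
\end{align}
Suppose that $k\ne l$. With $\Gamma_{\mathbb R}(s)=\pi^{-s/2}\Gamma(s/2)$ and $\Gamma_{\mathbb C}(s)=2(2\pi)^{-s}\Gamma(s)$, the archimedean factor is
\begin{align*}
L_\infty(s)=\Gamma_{\mathbb R}(s)\Gamma_{\mathbb C}(s+k-1)\Gamma_{\mathbb C}(s+l-1)\Gamma_{\mathbb C}(s+k+l-2)\Gamma_{\mathbb C}(s+|k-l|).
\end{align*}
A factor $\Gamma_{\mathbb C}(s+j)$ contributes $i^{2j+1}$ to the root number, so the root number is $1$. By Rankin-Selberg theory \cite{jpss,mw,gs}, the product of $L_\infty(s)$ and (\ref{series}) is entire, bounded in vertical strips, and invariant under $s\mapsto 1-s$. When $k$, $l$ and $|k-l|$ all have size $K$, the conductor has size $K^8$, and there are about $K^4$ pairs $(f,g)$.

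We use the harmonic average
\begin{align*}
\sumh_{f\in H_k}x_f=\frac{2\pi^2}{k-1}\sum_{f\in H_k}\frac{x_f}{L(1,\sym f)}.
\end{align*}
Sums over $k$ and $l$ always run over even integers. We prove

\begin{theorem}\label{main}
Let $W$ be a smooth function with compact support in $\{(x,y)\in(0,\infty)^2: x\ne y\}$. For any $\ep>0$ we have
\begin{align*}
\sum_{k,l}W\Big(\frac kK,\frac lK\Big)&\sumh_{f\in H_k}\ \sumh_{g\in H_l}L(\hf,\sym f\times\sym g)\\
&=\zeta(\tfrac32)\zeta(2)\sum_{k,l}W\Big(\frac kK,\frac lK\Big)\big(\log (kl|k^2-l^2|)+C\big)+O\big(K^{2-\frac1{90}+\ep}\big),
\end{align*}
where, with $\gamma$ denoting Euler's constant,
\begin{align*}
C=2\gamma+3\frac{\zeta'}{\zeta}(\tfrac32)+4\frac{\zeta'}{\zeta}(2)+\frac12\frac{\Gamma'}{\Gamma}(\tfrac14)-\frac12\log\pi-4\log 2\pi .
\end{align*}
\end{theorem}

\begin{corollary}\label{cor}
For any $\ep>0$ and all large $K$, there are at least $K^{2-\ep}$ pairs $f\in H_k$, $g\in H_l$, with $K\le k\le 2K$ and $3K\le l\le 4K$, such that
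\begin{align*}
L(\hf,\sym f\times\sym g)>0.
\end{align*}
\end{corollary}

Both results are unconditional. We know of no earlier proof that infinitely many of these central values are non-zero. The condition on the support of $W$ removes the pairs $f=g$, for which the $L$-function has a pole, together with the pairs for which the conductor drops. We have not optimized the exponent $\frac1{90}$. A positive proportion of non-vanishing would call for the second moment, which we are not able to estimate.

\subsection{Symmetry type and earlier work}

The family of symmetric squares has symplectic symmetry \cite{ils}. Due\~nez and Miller \cite{dm} studied the low-lying zeros of convolutions of two families, for test functions of restricted support, and found that the convolution of two symplectic families is again symplectic. The conjectures of Conrey, Farmer, Keating, Rubinstein and Snaith \cite{cfkrs} then predict a first moment which is linear in the logarithm of the conductor. Theorem \ref{main} confirms this prediction, including the constant term.

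For a single symmetric square the first moment is well understood (see \cite{lau,bf}). With an average over the weight, Khan \cite{khan} evaluated the mollified second moment and obtained a positive proportion of non-vanishing, and Das and Khan \cite{dk} treated the third moment. Huang and S\"odergren \cite{hs} have recently studied the first moment of the symmetric cube. There are also first moments on $GL(3)$ based on the Kuznetsov formula, such as those of Blomer and Comtat \cite{bc} in degree six and of Pan \cite{pan} for convolutions. The averages there are not restricted to self-dual forms.

\subsection{The method}

We describe the argument informally. Let $E(n)$ be the average of $\lambda_f(n^2)$ over forms of weight about $K$. Apart from the diagonal, the normalized moment resembles
\begin{align}\label{model}
\sum_{1<n\le K^4}\frac{E(n)^2}{\sqrt n},\qquad E(n)\approx \frac1{\sqrt n}\sum_{c\le n/K^2}\frac{S(n^2,1;c)}{\sqrt c}\,e\Big(\pm\frac{2n}{c}\Big).
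\end{align}
Weil's bound shows that the first sum is $O(K^{2+\ep})$. The additive large sieve improves this to $O(K^{\ep})$, but the main term is only $\log K$.

We apply Poisson summation in $n$ to the product of two Kloosterman sums, with moduli $c_1$ and $c_2$. The factor $e(2n/c)$ completes the square inside $S(n^2,1;c)$, as in \cite{ils,im,khan}, and so the complete sums can be evaluated.

The zero frequency gives a count of pairs $(c_1,c_2)$ which grows linearly with $n/K^2$. We do not need the constant of proportionality, since a zero placed in the approximate functional equation removes any linear term. This device is familiar from other moment problems, for example \cite{young}.

Only very small non-zero frequencies survive, and they lead to sums such as
\begin{align*}
\sum_{c_1,c_2\le K^2}\leg{1+4c_2}{c_1}\leg{1+4c_1}{c_2},
\end{align*}
in which any power saving will suffice. As a function of $c_1$ the summand has period about $K^4$, so the P\'olya-Vinogradov inequality saves nothing. However, $c_2$ and $1+4c_2$ are coprime. The Chinese remainder theorem therefore turns the product into a translate of a single character, and Burgess's bound applies to it.

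\section{The diagonal and the mixed terms}

Let $\mathcal M$ denote the left side of Theorem \ref{main}. Here we extract its main term and isolate the part $\mathcal O_{k,l}$, defined in (\ref{defO}) below, which contains two Kloosterman sums.

\begin{theorem}\label{reduction}
We have
\begin{align*}
\mathcal M=\sum_{k,l}W\Big(\frac kK,\frac lK\Big)\Big(\zeta(\tfrac32)\zeta(2)\big(\log (kl|k^2-l^2|)+C\big)+\mathcal O_{k,l}\Big)+O(K^{2-\frac47}).
\end{align*}
\end{theorem}

From now on $(k/K,l/K)$ lies in the support of $W$, the number $\ep>0$ is small and fixed, and $K$ is large. Implied constants may depend on $W$ and $\ep$. We write $X\lesssim Y$ or $X=\Ot(Y)$ if $X\ll K^{B\ep}Y$ for an absolute constant $B$. A quantity is negligible if it is $O_A(K^{-A})$ for every $A$. We put $e(x)=e^{2\pi ix}$ and $\widehat\psi(t)=\int\psi(x)e(-xt)dx$.

We will use the following consequence of Rankin's trick several times. If $n\le K^{O(1)}$, then only $\Ot(1)$ integers up to $K^{O(1)}$ are composed of primes dividing $n$.

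\subsection{Approximate functional equation}

Let $G(z)=(1-4z^2)e^{z^2}$ and
\begin{align*}
V(\xi)=V_{k,l}(\xi)=\frac1{2\pi i}\int_{(2)}\zeta(\tfrac32+3z)\frac{L_\infty(\frac12+z)}{L_\infty(\frac12)}G(z)\xi^{-z}\frac{dz}{z}.
\end{align*}

\begin{lemma}\label{afe}
We have
\begin{align}\label{afe1}
L(\hf,\sym f\times\sym g)=2\sum_{m,n\ge1}\frac{A_f(m,n)A_g(m,n)}{m\sqrt n}V(m^2n).
\end{align}
Regarding $k$ and $l$ as real variables, we have for any fixed $i,i',j,A\ge0$ that
\begin{align}\label{Vbound}
K^{i+i'}\xi^j\,\partial_k^i\partial_l^{i'}\partial_\xi^jV_{k,l}(\xi)\ll (1+\xi/K^4)^{-A}.
\end{align}
Moreover
\begin{align}\label{Vzero}
\int_0^\infty V(\xi)\xi^{-\frac12}d\xi=0.
\end{align}
\end{lemma}

\proof
Integrate the completed $L$-function at $\frac12+z$ against $G(z)/z$ on $\Re(z)=2$, move the line to $\Re(z)=-2$, and apply the functional equation. This gives (\ref{afe1}).

Four of the gamma factors have arguments of size $K$. So on a fixed line $\Re(z)=\sigma\ge-\frac17$, Stirling's formula gives
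\begin{align*}
K^{i+i'}\partial_k^i\partial_l^{i'}\frac{L_\infty(\frac12+z)}{L_\infty(\frac12)}\ll K^{4\sigma}(1+|z|)^{i+i'}.
\end{align*}
For (\ref{Vbound}) take $\sigma$ large when $\xi\ge K^4$. Otherwise take $\sigma=-\frac17$, which picks up the constant residue $\zeta(\frac32)$. Finally (\ref{Vzero}) holds by Mellin inversion, because $G(\frac12)=0$.
\endproof

\subsection{The Bessel function}

The average over the weight is needed only to discard Bessel functions of small argument.

\begin{lemma}\label{bessel}
{\rm(a)} Let $\psi$ be supported in a fixed compact subset of $(0,\infty)$, with $\psi^{(j)}\ll_j1$ for all $j\ge 0$. For $x>0$ and any integer $A\ge1$ we have
\begin{align*}
\sum_k i^k\psi\Big(\frac{k-1}K\Big)J_{k-1}(x)\ll_A (x/K^2)^A.
\end{align*}
{\rm(b)} For $k\asymp K$ and $x\ge K^{3/2}$ we have
\begin{align*}
J_{k-1}(x)=x^{-\frac12}\sum_\pm e^{\pm ix}Z_k^\pm(K^2/x),
\end{align*}
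where $Z_k^\pm$ and each of its derivatives is bounded on $[0,K^{1/2}]$, uniformly in $k$ and $K$.
\end{lemma}

\proof
(a) As in \cite[Lemma 5.8]{iwa}, the Fourier series of $\sin(x\cos\theta)$ shows that the sum equals
\begin{align*}
-\int_{\mathbb R}\widehat\psi(t)\sin\big(x\cos(2\pi t/K)\big)dt.
\end{align*}
By Taylor's theorem, $\sin(x\cos\theta)$ is a polynomial in $1-\cos\theta$ of degree less than $A$, plus $O((x\theta^2)^A)$. The polynomial contributes a combination of the values $\psi(j/K)$ with $|j|<A$, and these vanish. The remainder gives the stated bound.

(b) By Hankel's integral \cite[\S7.2]{watson} we may take $Z_k^\pm(y)$ to be a constant of modulus $(2\pi)^{-1/2}$ times
\begin{align*}
\frac1{\Gamma(k-\frac12)}\int_0^\infty e^{-t}t^{k-\frac32}\Big(1\pm\frac{ity}{2K^2}\Big)^{k-\frac32}dt .
\end{align*}
For $y\le K^{1/2}$, the $j$-th derivative in $y$ of the last factor is
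\begin{align*}
\ll_j (t/K)^j\exp\big(\min(kt^2K^{-3},\,ktK^{-3/2})\big).
\end{align*}
This is bounded for $t\le 10k$. For $t>10k$ it is $O((t/K)^je^{t/4})$, and that range contributes $O(e^{-5k/2}2^k)$.
\endproof

\subsection{Kloosterman sums}

Define
\begin{align}\label{defF}
F_c(u,v)=\frac{S(u^2,v^2;c)}{\sqrt c}\,e\Big(\frac{2uv}c\Big)=\frac1{\sqrt c}\sum_{\substack{y\bmod c\\(y,c)=1}}e\Big(\frac{\overline y(u+yv)^2}{c}\Big).
\end{align}
If $(u,c)=1$ then $F_c(u,v)=F_c(1,uv)$. Weil's bound and the Chinese remainder theorem give
\begin{align}
&|F_c(u,v)|\le\tau(c)(u^2,c)^{\frac12},\label{weil}\\
&F_{cc'}(u,v)=F_c(u,\overline{c'}v)F_{c'}(u,\overline cv)\quad\text{for }(c,c')=1.\label{twist}
\end{align}
For a prime $p\nmid 2u$ we have
\begin{align}\label{Fprime}
F_p(u,v)=\frac1{\sqrt p}\sum_{y\bmod p}\leg{y(y-4)}{p}e\Big(\frac{uvy}p\Big).
\end{align}
Indeed, both sides equal $-p^{-1/2}$ if $p|v$. Otherwise $S(u^2,v^2;p)=S(uv,uv;p)$, and the congruence $x+\overline x+2\equiv y$ has $1+(\frac{y(y-4)}p)$ solutions.

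\begin{lemma}\label{quartic}
For a prime $p\nmid 2ud$ and any integer $h$ we have
\begin{align*}
\Big|\frac1p\sum_{x\bmod p}F_p(u,dx^2)e\Big(\frac{hx}p\Big)\Big|\le \frac2{\sqrt p}.
\end{align*}
\end{lemma}

\proof
Insert (\ref{Fprime}) and evaluate the Gauss sum in $x$. The left side becomes
\begin{align*}
\frac1p\Big|\sum_{y\not\equiv0}\leg{y-4}{p}e\Big(\frac{-h^2\,\overline{4udy}}{p}\Big)\Big|.
\end{align*}
After the substitution $y\mapsto 16\overline y$, this sum is $\pm\sqrt pF_p(1,v)$ for some $v$, by (\ref{Fprime}). Now apply (\ref{weil}).
\endproof

\subsection{Proof of Theorem \ref{reduction}: the trace formula}

The Petersson formula states that
\begin{align}\label{pet}
\sumh_{f\in H_k}\lambda_f(u^2)\lambda_f(v^2)=1_{u=v}+2\pi i^k\sum_{c\ge1}\frac{S(u^2,v^2;c)}cJ_{k-1}\Big(\frac{4\pi uv}c\Big).
\end{align}
Fix a smooth function $U$ equal to $1$ on $[0,\frac12]$ and to $0$ on $[1,\infty)$. Let $E_k(u,v)$ be the last term of (\ref{pet}) with the factor $U(K^{2-\ep}c/uv)$ inserted. By Lemma \ref{bessel}(b),
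\begin{align}\label{defE}
E_k(u,v)=\frac1{\sqrt{uv}}\sum_\pm\sum_{c\ge1}F_c(\pm u,v)\Phi_k^\pm\Big(\frac{K^2c}{uv}\Big),
\end{align}
where each function $\Phi=\Phi_k^\pm$ is smooth on $[0,\infty)$ and satisfies
\begin{align}\label{Phi}
\Phi(y)=0\ \text{ for }y\ge K^\ep,\qquad \Phi^{(j)}\ll_j1\ \text{ for }j\ge0.
\end{align}

Insert (\ref{afe1}) and (\ref{coeff}) into $\mathcal M$ and apply (\ref{pet}) to $f$. The terms omitted from $E_k$ have $x=4\pi uv/c\ll K^{2-\ep}$. Summing them over $k$ by Lemma \ref{bessel}(a) and (\ref{Vbound}) produces the factor
\begin{align*}
(x/K^2)^A\ll K^{-(A-2)\ep}(uv/c)^2.
\end{align*}
The remaining sums converge and are $O(K^{O(1)})$, so these terms are negligible. We then do the same for $g$ and $l$.

The terms $u=v$ contribute to the average of $A_f(m,n)$ the quantity
\begin{align*}
\delta(m,n)=\sum_{m=d\alpha^2u,\ n=da^2u}\mu(d).
\end{align*}
This is multiplicative, and $\delta(p^i,p^j)=0$ unless $i\equiv j\bmod 2$. In that case put $t=\min(i,j)$. There are $\lfloor t/2\rfloor+1$ terms with $d=1$ and $\lfloor (t-1)/2\rfloor+1$ terms with $d=p$. Hence $\delta(m,n)=1$ if $m$ and $n$ are both squares, and $\delta(m,n)=0$ otherwise.

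Put
\begin{align*}
\mathcal E_k(m,n)=\sum_{m=d\alpha^2u,\ n=da^2v}\mu(d)E_k(u,v).
\end{align*}
Up to a negligible error, we have shown that
\begin{align*}
\mathcal M=\sum_{k,l}W\Big(\frac kK,\frac lK\Big)(\mathcal D+\mathcal C_k+\mathcal C_l+\mathcal O_{k,l}).
\end{align*}
Here
\begin{align}\label{defO}
\mathcal O_{k,l}=2\sum_{m,n\ge1}\frac{V(m^2n)}{m\sqrt n}\mathcal E_k(m,n)\mathcal E_l(m,n),
\end{align}
and $\mathcal D$, $\mathcal C_k$, $\mathcal C_l$ are the same sum with $\mathcal E_k\mathcal E_l$ replaced by $\delta$, $\delta\mathcal E_k$, $\delta\mathcal E_l$ respectively.

\subsection{Proof of Theorem \ref{reduction}: the diagonal}

Summing over squares $m$ and $n$ gives
\begin{align*}
\mathcal D=\frac2{2\pi i}\int_{(2)}\zeta(1+2z)\zeta(\tfrac32+3z)\zeta(2+4z)\frac{L_\infty(\frac12+z)}{L_\infty(\frac12)}G(z)\frac{dz}z.
\end{align*}
The integral on $\Re(z)=-\frac17$ is $O(K^{-4/7})$. The double pole at $z=0$ contributes
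\begin{align*}
\zeta(\tfrac32)\zeta(2)\Big(\frac{L_\infty'}{L_\infty}(\hf)+2\gamma+3\frac{\zeta'}\zeta(\tfrac32)+4\frac{\zeta'}\zeta(2)\Big).
\end{align*}
By Stirling's formula the expression in brackets is $\log(kl|k^2-l^2|)+C+O(K^{-1})$.

\subsection{Proof of Theorem \ref{reduction}: the mixed terms}

If $n=da^2v$ is a square and $d$ is square-free, then $v=dx^2$ for an integer $x$. So $\mathcal C_k$ is bounded by a constant times
\begin{align}\label{mixed}
\sum_{\substack{d,\alpha,u,a\ge1\\ m=d\alpha^2u}}\frac1{mda\sqrt{ud}}\sum_\pm\sum_c\Big|\sum_{x\ge1}\frac{F_c(\pm u,dx^2)}{x^2}\Phi_k^\pm\Big(\frac{K^2c}{udx^2}\Big)V\big((mdax)^2\big)\Big|.
\end{align}
Restrict $x$ to a dyadic interval of size $X$. Up to negligible errors, we may suppose that $X\lesssim K^2/mda$. Then $c\le C_0$, where $C_0\lesssim udX^2/K^2\lesssim X$.

Write $c=c_0c'$, where $c'$ is the product of the primes $p\nmid 2m$ with $p\|c$. We complete the sum over $x$ and factor it by (\ref{twist}). At the primes dividing $c'$ we use Lemma \ref{quartic}, and at $c_0$ we use (\ref{weil}). After partial summation, the sum over $x$ is
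\begin{align*}
\lesssim X^{-2}(X+c)(m^2,c_0)^{\frac12}c'^{-\frac12}\lesssim X^{-1}(m^2,c_0)^{\frac12}c'^{-\frac12}.
\end{align*}
The number $c_0$ is square-full apart from primes dividing $2m$. So the sum over $c$ is
\begin{align*}
\lesssim X^{-1}C_0^{\frac12}\sum_{c_0\le C_0}(m^2,c_0)^{\frac12}c_0^{-\frac12}\lesssim\frac{\sqrt{ud}}K.
\end{align*}
Thus (\ref{mixed}) is $\Ot(K^{-1})$. The same bound holds for $\mathcal C_l$, and Theorem \ref{reduction} follows.

\section{A double sum of Jacobi symbols}

This section contains the estimate which we will apply to the non-zero frequencies. For odd $q$ define
\begin{align*}
\rho_q(y)=\frac1q\sum_{x\bmod q}F_q(1,x)e\Big(\frac{xy}q\Big).
\end{align*}

\begin{theorem}\label{double}
Let $Q\ge2$. Let $h,v_1,v_2$ be non-zero integers and $b,P$ positive integers, all at most $Q^A$ in absolute value, with $2bv_1v_2|P$. Suppose that $\theta(q_1,q_2)$ and $\Psi(q_1,q_2)$ are bounded by $1$. Suppose also that, as functions of $q_1$ for each fixed $q_2$, the first has period $b$ and the second has total variation at most $1$. Then
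\begin{align*}
\sum_{\substack{q_1,q_2\le Q\\ (q_1,q_2)=(q_1q_2,P)=1}}\theta(q_1,q_2)\Psi(q_1,q_2)\rho_{q_1}(h\overline{v_1q_2})\rho_{q_2}(h\overline{v_2q_1})\ll_A |h|(b|v_1|)^{\frac1{10}}Q^{\frac{39}{40}+\ep}.
\end{align*}
\end{theorem}

\noindent The trivial bound is $Q^{1+\ep}$. In this section only, the value of $\ep$ may change from line to line.

\subsection{The complete sums}

Up to normalization, the numbers $\rho_q(y)$ are coefficients of Zagier's $L$-series (see \cite{sy}). Part (c) below is the evaluation used by Khan in \cite[\S3]{khan}.

\begin{lemma}\label{rho}
The function $\rho_q(y)$ is multiplicative in $q$ and has the following properties.

{\rm(a)} If $q$ is square-free then $\rho_q(y)=q^{-1/2}\big(\frac{y(y+4)}{q}\big)$.

{\rm(b)} We have $\sum_{y\bmod q}|\rho_q(y)|^2\le\tau(q)^2$ and $\sum_{q\le Q}\max_y|\rho_q(y)|\ll Q^{\frac12+\ep}$.

{\rm(c)} We have $\rho_q(0)=\phi(q)/q$ if $q$ is a square, and $\rho_q(0)=0$ otherwise.
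\end{lemma}

\proof
Multiplicativity follows from (\ref{twist}), and (a) from (\ref{Fprime}). The first bound in (b) is Parseval's identity together with (\ref{weil}). For the second, write $q=sn$ with $s$ square-full, $n$ square-free and $(s,n)=1$, so that $|\rho_q(y)|\le\tau(s)n^{-1/2}$.

For (c), sum the last expression in (\ref{defF}) over $v$. Evaluating the Gauss sums gives $\rho_q(0)=\varepsilon_qq^{-1}\sum_{y\bmod q}(\frac yq)$, where $\varepsilon_q$ is $1$ or $i$ according as $q\equiv1$ or $3\bmod 4$.
\endproof

\subsection{Proof of Theorem \ref{double}: large square-full parts}

Write $q_i=s_in_i$ as in the proof of Lemma \ref{rho}, and let $S>0$ be a parameter. The map $q_2\mapsto h\overline{v_1q_2}$ is at most $|h|$-to-one on the units modulo $q_1$. So Lemma \ref{rho}(b) gives
\begin{align*}
\sum_{\substack{q_1\le Q\\ s_1>S}}\ \sum_{q_2\le Q}|\rho_{q_1}(h\overline{v_1q_2})|^2\ll |h|Q\sum_{\substack{q_1\le Q\\ s_1>S}}\frac{\tau(q_1)^2}{q_1}\ll|h|Q^{1+\ep}S^{-\frac12}.
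\end{align*}
Without the condition $s_1>S$ the bound is $|h|Q^{1+\ep}$. The same holds with the indices exchanged. By the Cauchy-Schwarz inequality, the terms with $\max(s_1,s_2)>S$ contribute
\begin{align}\label{tail}
\ll|h|Q^{1+\ep}S^{-\frac14}.
\end{align}

\subsection{Proof of Theorem \ref{double}: Burgess's bound}

We use the case $r=2$ of Burgess's theorem \cite{burgess}. It states that the sum of a non-principal character modulo $q$ over any $H$ consecutive integers is $O(H^{1/2}q^{3/16+\ep})$.

Let $s_1,s_2\le S$. Fix $s_1$ and $q_2$, and put
\begin{align*}
\Delta=h(h+4v_1q_2),\qquad D=8bs_2.
\end{align*}
By Lemma \ref{rho}, the product of the two $\rho$ factors is
\begin{align*}
\frac{\rho_{s_1}(h\overline{v_1q_2})\rho_{s_2}(h\overline{v_2s_1n_1})}{\sqrt{n_1n_2}}\leg{h}{n_2}\leg{\Delta}{n_1}\leg{h+4v_2s_1n_1}{n_2}.
\end{align*}
We may assume that $(h,n_2)=1$, and then $(\Delta,n_2)=1$. Also $(Dv_2s_1,n_2)=1$. As functions of $n_1$, the factor $\rho_{s_1}$ is constant, while $\rho_{s_2}$ and $\theta$ have period $D$.

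Suppose that $\Delta\ne0$, and put $P'=Ps_1q_2\Delta$. We claim that for $X\le Q$ and any function $\theta'$ of period $D$ bounded by $1$,
\begin{align}\label{claim}
\sum_{\substack{n\le X\\(n,P')=1}}\mu^2(n)\theta'(n)\leg\Delta n\leg{h+4v_2s_1n}{n_2}\ll Q^\ep\Big((DX)^{\frac12}(n_2|\Delta|)^{\frac3{16}}+\frac X{n_2}\Big).
\end{align}

To prove this, replace $(\frac\Delta n)$ by the primitive real character $\chi(n)$ which induces it. We have $\chi=\chi_1\cdot(\frac{\cdot}{\Delta'})$, where the conductor of $\chi_1$ divides $D$, and $\Delta'$ is a positive square-free divisor of $\Delta$ coprime to $D$. Use the identity
\begin{align*}
\mu^2(n)1_{(n,P')=1}=\sum_{j^2|n}\ \sum_{j'|(n,P')}\mu(j)\mu(j').
\end{align*}
Put $J=[j^2,j']$ and $n_2'=n_2/(n_2,J)$, and write $n=J(a+Dx)$ with $1\le a\le D$.

For fixed $j,j'$ and $a$, the summand is a bounded constant times
\begin{align*}
\leg{x+x_1}{\Delta'}\leg{x+x_2}{n_2'}
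\end{align*}
for certain integers $x_1,x_2$. Since $(\Delta',n_2')=1$, there is an $x_0$ with $x_0\equiv x_1\bmod\Delta'$ and $x_0\equiv x_2\bmod n_2'$. The product is then $(\frac{x+x_0}{\Delta'n_2'})$.

If $\Delta'n_2'>1$, we apply Burgess's bound to the sum over $x$ and the Cauchy-Schwarz inequality to the sum over $a$. This gives
\begin{align*}
\ll (DX/J)^{\frac12}(n_2|\Delta|)^{\frac3{16}+\ep},
\end{align*}
and $\sum_{j,j'}J^{-1/2}\ll Q^\ep$. If $\Delta'n_2'=1$ then $n_2|J$, and we use the trivial bound $X/J\le X/[j^2,n_2]$. Its sum over $j$ and $j'$ is $O(Q^\ep X/n_2)$. This proves (\ref{claim}).

We now insert $\Psi n_1^{-1/2}$ by partial summation, and use $n_2|\Delta|\ll h^2|v_1|Q^2$. The contribution of our fixed $s_1$ and $q_2$ is
\begin{align*}
\ll Q^\ep n_2^{-\frac12}\Big(|h|(bs_2|v_1|)^{\frac12}Q^{\frac38}+\frac{Q^{\frac12}}{n_2}\Big).
\end{align*}
This bound also holds if $\Delta=0$, since then only $n_1=1$ contributes. Summing over $n_2\le Q/s_2$ and over the $O(S)$ pairs $s_1,s_2$ gives
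\begin{align}\label{body}
\ll |h|(b|v_1|)^{\frac12}SQ^{\frac78+\ep}.
\end{align}
The theorem follows from (\ref{tail}) and (\ref{body}) on taking $S=Q^{1/10}(b|v_1|)^{-2/5}$.

\section{The off-diagonal}

We now bound (\ref{defO}). No further use is made of the average over $k$ and $l$.

\begin{theorem}\label{off}
We have $\mathcal O_{k,l}\lesssim K^{-1/90}$.
\end{theorem}

\subsection{Poisson summation}

Open $\mathcal E_k$ and $\mathcal E_l$, giving their variables the subscripts $1$ and $2$. Fix $m,d_i,\alpha_i,a_i$ and the two signs in (\ref{defE}). Then $n=r\nu$ for an integer $\nu$, where $r=[d_1a_1^2,d_2a_2^2]$. Define
\begin{align*}
&r_i=\frac r{d_ia_i^2},\qquad u_i=\pm\frac m{d_i\alpha_i^2},\qquad w_i=u_ir_i,\\
&w=|w_1w_2|^{\frac12},\qquad M=m\sqrt r,\qquad R=m[a_1,a_2].
\end{align*}
The number $r$ is a multiple of $[a_1,a_2]^2$ and a divisor of $m[a_1,a_2]^2$. Also $r_1r_2\le r$. So every prime dividing $w_1w_2$ divides $R$, and
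\begin{align}\label{sizes}
R\le M,\qquad w\le M,\qquad |w_i|\le R^2.
\end{align}
All of $m,d_i,\alpha_i,a_i$ divide $R$, so each value of $R$ arises $O(R^\ep)$ times.

Apart from the factor $2\mu(d_1)\mu(d_2)$, the contribution of our fixed choice to $\mathcal O_{k,l}$ is
\begin{align*}
\mathcal S=\frac1{Mw}\sum_{c_1,c_2\ge1}\ \sum_{\nu\ge1}F_{c_1}(u_1,r_1\nu)F_{c_2}(u_2,r_2\nu)\Omega(\nu),
\end{align*}
where
\begin{align*}
\Omega(\nu)=\nu^{-\frac32}V(M^2\nu)\Phi_1\Big(\frac{K^2c_1}{|w_1|\nu}\Big)\Phi_2\Big(\frac{K^2c_2}{|w_2|\nu}\Big)
\end{align*}
and $\Phi_1,\Phi_2$ satisfy (\ref{Phi}). The function $\Omega$ is supported on
\begin{align}\label{nu0}
\nu\ge\nu_0=K^{2-\ep}\max_i\frac{c_i}{|w_i|}\ge \frac{K^{2-\ep}\sqrt{c_1c_2}}w,
\end{align}
and satisfies
\begin{align}\label{Omega}
\nu^j\Omega^{(j)}(\nu)\ll_{j,A} K^{j\ep}\nu^{-\frac32}(1+M^2\nu/K^4)^{-A}.
\end{align}
Hence a pair $c_1,c_2$ gives a negligible contribution unless $c_i\le C_i=K^{2+2\ep}|w_i|/M^2$ for $i=1,2$. By (\ref{sizes}),
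\begin{align}\label{Csize}
C_i\le K^{2+2\ep},\qquad \sqrt{C_1C_2}\le K^{2+2\ep}/M.
\end{align}
In particular the terms with $M>K^3$ are negligible in total, and we assume that $M\le K^3$.

Let $q=[c_1,c_2]$. Poisson summation in $\nu$ gives
\begin{align}\label{poisson}
\mathcal S=\frac1{Mw}\sum_{c_1,c_2}\sum_{h\in\mathbb Z}T(h)\widehat\Omega(h/q),
\end{align}
where
\begin{align*}
T(h)=\frac1q\sum_{x\bmod q}F_{c_1}(u_1,r_1x)F_{c_2}(u_2,r_2x)e\Big(\frac{hx}q\Big).
\end{align*}
We write $\mathcal S=\mathcal S_0+\mathcal S_1$, where $\mathcal S_0$ is the contribution of $h=0$.

To factor $T(h)$, write $c_i=b_iq_i$, where $b_i$ is the part of $c_i$ composed of primes dividing $2R\,(c_1,c_2)$. Put $b=[b_1,b_2]$. Then $b_1,b_2$ run over the pairs for which each prime $p\nmid2R$ divides both or neither. The variables $q_1,q_2$ are subject only to
\begin{align*}
(q_1,q_2)=(q_1q_2,2Rb)=1.
\end{align*}
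By (\ref{twist}) and the Chinese remainder theorem,
\begin{align}\label{factor}
T(h)=T_b(h)\rho_{q_1}(h\overline{v_1q_2})\rho_{q_2}(h\overline{v_2q_1}),\qquad v_i=w_ib/b_i,
\end{align}
where
\begin{align*}
T_b(h)=\frac1b\sum_{x\bmod b}F_{b_1}(u_1,\overline{q_1}r_1x)F_{b_2}(u_2,\overline{q_2}r_2x)e\Big(\frac{hx\overline{q_1q_2}}b\Big).
\end{align*}
This last sum depends on $q_1$ and $q_2$ only modulo $b$. For $b_i\le K^{O(1)}$, the bound (\ref{weil}) gives
\begin{align}\label{kappa}
T_b(h)\lesssim\kappa,\qquad\text{where}\quad \kappa=(m^2,b_1)^{\frac12}(m^2,b_2)^{\frac12}\le R^2.
\end{align}
We also have
\begin{align}\label{bsum}
\sum_{b_1,b_2\le K^{O(1)}}\kappa\,(b_1b_2)^{-\frac12}\lesssim1.
\end{align}
Indeed, there are $\Ot(1)$ choices for the parts composed of primes dividing $2R$, and each has weight at most $1$. Every other prime contributes an Euler factor $1+p^{-1}+O(p^{-3/2})$.

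\subsection{The zero frequency}

We have
\begin{align}\label{S0}
\mathcal S_0=\frac1{Mw}\int_0^\infty V(M^2\nu)B(\nu/K^2)\nu^{-\frac32}d\nu,
\end{align}
where
\begin{align*}
B(X)=\sum_{c_1,c_2\ge1}T(0)\Phi_1\Big(\frac{c_1}{|w_1|X}\Big)\Phi_2\Big(\frac{c_2}{|w_2|X}\Big).
\end{align*}

\begin{lemma}\label{linear}
Let $Y=K^{1/5}$. For $0<X\le K^3$ we have $B(X)\lesssim wX$ and
\begin{align*}
B(X)=\beta X+\Ot\Big(wR^2\big(Y^{-\frac16}X+Y^{\frac94}X^{\frac34}\big)\Big),
\end{align*}
where $\beta\ll K^{O(1)}$ does not depend on $X$.
\end{lemma}

\proof
By (\ref{factor}) and Lemma \ref{rho}(c), only the terms with $q_1=x_1^2$ and $q_2=x_2^2$ contribute. Put $N_i=(|w_i|X/b_i)^{1/2}$. There are $\Ot(N_i)$ choices for $x_i$, so the first assertion follows from (\ref{kappa}) and (\ref{bsum}).

Call the pair $c_1,c_2$ exceptional if $w_1c_2+w_2c_1=0$. We write
\begin{align*}
B=B_1+B_2+B_3-B_4.
\end{align*}
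Here $B_1$ is the sum over all pairs with $b_1b_2\le Y$, and $B_2$ is the sum over the non-exceptional pairs with $b_1b_2>Y$. Further, $B_3$ is the sum over all exceptional pairs, and $B_4$ is the sum over the exceptional pairs with $b_1b_2\le Y$.

We will use an elementary estimate. Let $\psi$ be smooth on $[0,\infty)$ and supported on $[0,K^\ep]$, with $\psi,\psi'\lesssim1$. If $J$ divides both $a$ and $D$, then for every $N>0$,
\begin{align}\label{euler}
\sum_{\substack{x\ge1\\x\equiv a\bmod D}}\psi\Big(\frac xN\Big)=\frac ND\int_0^\infty\psi(t)dt+\Ot\big(\min(1,N/J)\big).
\end{align}
This holds because the sum and the main term are both $\Ot(N/J)$, while their difference is $\Ot(1)$ by partial summation.

$\bullet$ \emph{The sum $B_1$.} Fix $b_1,b_2$ and the reduced residue classes of $x_1,x_2$ modulo $b$. This fixes $T_b(0)$. The remaining arithmetic weight is
\begin{align*}
1_{(x_1,x_2)=1}\prod_{i=1}^2 1_{(x_i,2R)=1}\frac{\phi(x_i)}{x_i}=\sum_{j_0|(x_1,x_2)}\mu(j_0)\prod_{i=1}^2\ \sum_{j_i|x_i}\frac{\mu(j_i)(j_i,2R)}{j_i}.
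\end{align*}
Put $J_i=[j_0,j_i]$. For fixed $j_0,j_1,j_2$, each $x_i$ runs over an arithmetic progression of multiples of $J_i$, or over the empty set. Apply (\ref{euler}) to each, with $\psi(t)=\Phi_i(t^2)$. The main term is $N_1N_2$ times a constant which is independent of $X$ and is $\Ot(1/J_1J_2)$. Thus it is linear in $X$. The error is
\begin{align*}
\lesssim\Big(\frac{N_1}{J_1}\Big)^{\frac12}\frac{N_2}{J_2}+\frac{N_1}{J_1}\Big(\frac{N_2}{J_2}\Big)^{\frac12}\ll\frac{wX^{\frac34}}{(b_1b_2)^{\frac14}}\,j_0^{-\frac54}(j_1j_2)^{-\frac18}.
\end{align*}
The sums over $j_0,j_1,j_2$ converge absolutely and are $\Ot(1)$. There are at most $Y^2$ pairs of residue classes. So (\ref{bsum}) gives
\begin{align*}
B_1=\beta_1X+\Ot(wY^{\frac94}X^{\frac34}).
\end{align*}

$\bullet$ \emph{The sum $B_2$.} Let $p\nmid2R$ be a prime with $p\|c_1$ and $p\|c_2$. Put $z_i\equiv w_i\overline{(c_i/p)}\bmod p$. By (\ref{twist}) and (\ref{Fprime}), the factor of $T(0)$ at $p$ is
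\begin{align}\label{local}
\frac1p\sum_{x\bmod p}F_p(1,z_1x)F_p(1,z_2x)=\frac1p\sum_{y\not\equiv0}\leg{(y-4z_1)(y+4z_2)}{p}.
\end{align}
This equals $1-2/p$ if $z_1+z_2\equiv0$. Otherwise it is at most $2/p$ in absolute value.

Let $t$ be the product of all such primes. Write $b_i=tb_i'$ and
\begin{align*}
\Delta=w_1b_2'q_2+w_2b_1'q_1.
\end{align*}
Then $\Delta\ne0$, as the pair is not exceptional. For $p|t$, the condition $z_1+z_2\equiv0$ means that $p|\Delta$. Therefore $T(0)\lesssim R^2(t,\Delta)/t$.

Restrict $t$ to a dyadic interval $[t_0,2t_0)$. For fixed $b_i'$ and $q_i$, the sum of $(t,\Delta)/t$ is $O(\tau(|\Delta|))$. For fixed $b_i'$, the number of pairs of squares $q_1,q_2$ is
\begin{align*}
\lesssim wX(t_0^2b_1'b_2')^{-\frac12}\ll wXY^{-\frac16}(b_1'b_2')^{-\frac13},
\end{align*}
since $4t_0^2b_1'b_2'>Y$. If a prime $p\nmid2R$ divides $b_1'b_2'$, then so does $p^3$. Hence $\sum(b_1'b_2')^{-1/3}\lesssim1$, and
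\begin{align*}
B_2\lesssim wR^2Y^{-\frac16}X.
\end{align*}

$\bullet$ \emph{The sum $B_3$.} This is empty unless $w_1w_2<0$. In that case let $\omega=(w_1,w_2)$. The exceptional pairs are $c_i=n|w_i|/\omega$ with $n\ge1$, and their weight is $\psi(n/\omega X)$, where $\psi=\Phi_1\Phi_2$.

In the factor of $T(0)$ at a prime $p$, multiply the summation variable by the part of $n$ coprime to $p$. This shows that the factor depends on $n$ only through the power of $p$ dividing $n$. Write $n=n_0n_1$, with $n_0$ composed of primes dividing $2R$ and $(n_1,2R)=1$. Then
\begin{align*}
T(0)=\eta_0(n_0)\eta(n_1),\qquad \eta_0(n_0)\lesssim R^2\tau(n_0)^2,
\end{align*}
where $\eta$ is multiplicative and supported on the integers coprime to $2R$. By (\ref{local}) and (\ref{weil}), we have $\eta(p)=1-2/p$ and $|\eta(p^j)|\le(j+1)^2$ for $p\nmid 2R$.

It follows that $\eta(n_1)=\sum_{j|n_1}\eta'(j)$, with $\sum_{j\ge1}|\eta'(j)|j^{-3/4}\lesssim1$. For each $n_0$ and $j$ we apply (\ref{euler}) with $D=J=1$ and $N=\omega X/n_0j$, bounding $\min(1,N)$ by $N^{3/4}$. Since $\omega\le w$ and $\sum\tau(n_0)^2n_0^{-3/4}\lesssim1$, we obtain
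\begin{align*}
B_3=\beta_3X+\Ot(wR^2X^{\frac34}).
\end{align*}

$\bullet$ \emph{The sum $B_4$.} An exceptional pair has $q_1=q_2=1$, and it contributes only if $b_1b_2\lesssim w^2X^2$. So (\ref{bsum}) gives
\begin{align*}
B_4\lesssim\sum_{b_1b_2\le Y}\kappa\Big(\frac{w^2X^2}{b_1b_2}\Big)^{\frac38}\lesssim wY^{\frac18}X^{\frac34}.
\end{align*}
The lemma follows, with $\beta=\beta_1+\beta_3$.
\endproof

We return to (\ref{S0}). The range $\nu>K^5$ is negligible, both for $B(X)$ and for $\beta X$, by (\ref{Vbound}) and trivial estimates. For $\sigma=1$ and $\sigma=\frac34$ we have
\begin{align*}
\int_0^\infty|V(M^2\nu)|(\nu/K^2)^\sigma\nu^{-\frac32}d\nu\ll K^{2\sigma-2}M^{1-2\sigma}.
\end{align*}
The first part of Lemma \ref{linear} therefore gives $\mathcal S_0\lesssim M^{-2}$. When we use the second part, the term $\beta X$ integrates to zero by (\ref{Vzero}), leaving
\begin{align*}
\mathcal S_0\lesssim R^2\big(M^{-2}K^{-\frac1{30}}+M^{-\frac32}K^{-\frac1{20}}\big).
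\end{align*}
As $M\ge R$, we conclude that
\begin{align}\label{S0final}
\mathcal S_0\lesssim\min\big(R^{-2},RK^{-\frac1{30}}\big).
\end{align}

\subsection{The non-zero frequencies}

Integrating by parts and using (\ref{nu0}) and (\ref{Omega}), we see that $\widehat\Omega(h/q)$ decays rapidly outside the range
\begin{align*}
c_i\le C_i,\qquad |h|\le \frac{K^{2\ep}q}{\nu_0}\le\frac{K^{3\ep}w\sqrt{c_1c_2}}{K^2(c_1,c_2)}.
\end{align*}
By (\ref{sizes}) and (\ref{Csize}) we have $w\sqrt{C_1C_2}\le K^{2+2\ep}$. Since $h\neq0$, we may therefore restrict $\mathcal S_1$, with a negligible error, to
\begin{align}\label{range}
c_i\le C_i,\qquad|h|(c_1,c_2)\le K^{5\ep},\qquad w\sqrt{c_1c_2}\ge K^{2-3\ep}.
\end{align}
Every prime dividing $b_1b_2$ divides $2R\,(c_1,c_2)$. So only $\Ot(1)$ triples $(h,b_1,b_2)$ occur, and we fix one of them.

In the range (\ref{range}) we have $\nu_0\ge K^{4-4\ep}/w^2$, and so
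\begin{align*}
\widehat\Omega\Big(\frac h{bq_1q_2}\Big)\ll\nu_0^{-\frac12}\lesssim\frac w{K^2}.
\end{align*}
The bound $\Ot(w/K^2)$ persists after applying $q_1\partial/\partial q_1$. To see this, substitute $\nu=q_1\nu'$ in the Fourier integral, which removes $q_1$ from the exponential. For fixed $q_2$, the conditions (\ref{range}) confine $q_1$ to an interval. So the product of $\widehat\Omega$ and the indicator function of (\ref{range}) has total variation $\Ot(w/K^2)$ in $q_1$.

We now insert (\ref{factor}) into (\ref{poisson}) and estimate the sum over $q_i\le C_i/b_i$ in two ways. The first uses Lemma \ref{rho}(b) and (\ref{Csize}). The second uses Theorem \ref{double} with $Q=K^{2+2\ep}$ and $P=2Rb|v_1v_2|$, taking $\theta$ proportional to $T_b(h)$. Since $b|v_1|\le(Rb_1b_2)^2$, the contribution of our triple is
\begin{align*}
\lesssim\frac\kappa M\min\Big(\frac1{M\sqrt{b_1b_2}},\ (Rb_1b_2)^{\frac15}K^{-\frac1{20}}\Big).
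\end{align*}

The first entry gives $M^{-2}$, because $\kappa\le\sqrt{b_1b_2}$. The geometric mean of the two entries with weights $\frac13$ and $\frac23$ is
\begin{align*}
M^{-\frac13}R^{\frac2{15}}(b_1b_2)^{-\frac1{30}}K^{-\frac1{30}}\le K^{-\frac1{30}},
\end{align*}
and $\kappa/M\le R$. Hence
\begin{align}\label{S1final}
\mathcal S_1\lesssim\min\big(R^{-2},RK^{-\frac1{30}}\big).
\end{align}

\subsection{Completing the proofs}

By (\ref{S0final}) and (\ref{S1final}),
\begin{align*}
\mathcal O_{k,l}\lesssim\sum_{R\le K^3}\min\big(R^{-2},RK^{-\frac1{30}}\big)\ll K^{-\frac1{90}}.
\end{align*}
This is Theorem \ref{off}. Since $\ep$ is arbitrary, Theorem \ref{main} now follows from Theorem \ref{reduction}.

For Corollary \ref{cor}, choose a non-zero $W\ge0$ supported on $[1,2]\times[3,4]$. Then $\mathcal M\gg K^2\log K$. The central values are real, and they are $O(K^{2+\ep})$ by Lemma \ref{afe} and Deligne's bound. By Hoffstein and Lockhart \cite{hl}, each of the two harmonic weights is $O(K^{-1+\ep})$. So a single pair $(f,g)$ contributes $O(K^{3\ep})$ to $\mathcal M$, and at least $K^{2-3\ep}$ pairs must contribute a positive amount. The corollary follows on replacing $\ep$ by $\ep/3$.

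\end{document}
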